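\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Integer}{{\mathbb Z}}
\newcommand{\lra}{\leftrightarrow}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Criticality of the random-cluster model\\ on arbitrary rhombic quad-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The random-cluster model with $1\le q\le4$, which includes bond percolation, is
considered on an arbitrary isoradial graph with its canonical weights. We prove
the box-crossing property with constants depending on $q$ alone. No periodicity,
bound on the angles or square-grid property is assumed. The proof rests on a
probabilistic version of the B\"acklund transformation which inserts and erases
the strips of a quad-graph. It follows that on every isoradial graph the
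canonical weights are critical, the critical measure is unique, and the one-arm
probability agrees up to constants with that of the square lattice.
\end{abstract}

\section{Introduction}\label{s:intro}

The random-cluster measure
\[
 \phi(\omega)=\frac1Z\,y^{|\omega|}q^{k(\omega)},
\]
where $\omega$ is a set of edges in a finite part of the square lattice and
$k(\omega)$ is the number of its components, unifies bond percolation ($q=1$)
with the Ising and Potts models. For $q\ge1$ its critical point is $y=\sqrt q$
\cite{BD}. For $1\le q\le4$, the range considered throughout this paper, the
critical model has the {\em box-crossing property} \cite{DST}: a rectangle of a
given shape is crossed with probability bounded away from 0 and 1 at all scales.

The model has a canonical version on any tiling of the plane by unit rhombi.
Colour the vertices alternately black and white. The diagonals joining black
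vertices form an {\em isoradial graph}, and the diagonal which bisects the angle
$\theta$ receives the weight
\begin{equation}\label{weights}
 y=\sqrt q\,x(\theta),\qquad
 x(\theta)=\frac{\sin\eta\theta}{\sin\eta(\pi-\theta)},\qquad
 \sqrt q=2\cos\pi\eta,\quad 0\le\eta\le\tfrac13,
\end{equation}
with $x(\theta)=\theta/(\pi-\theta)$ at $q=4$. These weights come from the work
of Baxter \cite{Bax} and Kenyon \cite{Ken}. The problem we address is whether
they are critical, with the box-crossing property, on {\em every} isoradial
graph; see \cite{G14} for a survey.

Grimmett and Manolescu \cite{GM} proved this for $q=1$ under two assumptions: the
angles are bounded away from $0$ and $\pi$, and the strips of the tiling contain a
square grid with bounded gaps. Duminil-Copin, Li and Manolescu \cite{DLM} treated
$1\le q\le4$ on doubly periodic graphs, with uniform bounds for a special
degenerating family of square lattices. They also noted that their proof extends
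to the class of \cite{GM}. At $q=2$ fermionic observables make the grid unnecessary
\cite{CS} and allow a much weaker nondegeneracy condition \cite{Mah}. Recently
Hansen and Manolescu \cite{HM} proved large-scale universality for doubly periodic
graphs. They name flat rhombi and the lack of a grid as the two obstacles in the
general case, where even the uniqueness of the infinite-volume measure is stated
only as an expectation.

We remove both assumptions. The idea comes from the paper of Adler and Veselov
\cite{AV} on the Cauchy problem for 3D consistent equations. There an arbitrary
quad-graph is studied by inserting and erasing strips by means of the B\"acklund
transformation, and the data on a path are shown to be insensitive to the
internal structure of the graph. Accordingly, we do not look for a grid inside the
given tiling. We insert a grid of our own around a path, and then estimate what
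happens to the clusters when it is erased.

Sections \ref{s:model} and \ref{s:cross} contain the definitions, the known facts
which we use, and some examples. In Section \ref{s:BT} we show that erasing $n$
strips moves the clusters by $O(n)$, with an absolute constant, however flat the
rhombi are. In Section \ref{s:uniq} this gives the uniqueness of the measure
(Theorem \ref{th:uniq}) and a way to transplant a path into a simpler tiling.

The main result is Theorem \ref{th:main} in Section \ref{s:main}: all isoradial
graphs have the box-crossing property, with constants depending only on $q$. In
Section \ref{s:phase} we deduce that the one-arm probability is universal up to
constants (Theorem \ref{th:arm}) and that a sharp phase transition occurs exactly
at the weights (\ref{weights}) (Theorem \ref{th:phase}).

\section{Random-cluster model on quad-graphs}\label{s:model}

By a {\em rhombic quad-graph} $\Gamma$ we mean a locally finite edge-to-edge
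tiling of the whole plane by unit rhombi, with a bipartite colouring of its
vertices. A finite tiling of a convex polygon by such rhombi is called simply a
{\em polygon}. A {\em strip} is a maximal sequence of faces adjacent along
parallel edges. A {\em path} is a finite path along the edges of the tiling,
unless it is called black or white, in which case it follows the diagonals. A path
is {\em monotone} if all its edge vectors have positive scalar product with some
unit vector $\nu$. We need three geometric facts.

(a) In a polygon, two monotone paths with the same initial and final vertices
consist of the same vectors, up to order. Indeed, a strip divides the polygon in
two, and successive crossings of it have opposite vectors. So a monotone path
crosses exactly the strips which separate its ends, once each.

(b) Any two vertices of $\Gamma$ are joined by a monotone path
\cite[Lemma A.2]{BG}; see also \cite[Lemma 18]{BMS}.

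(c) Any finite set of faces of $\Gamma$ can be completed to a polygon, which need
not be a part of $\Gamma$ \cite[Section 4.1]{dT}; see also \cite[Section 2]{HM}.
The construction involves only finitely many faces of $\Gamma$, so the standing
assumption of \cite{dT} that there are finitely many different angles plays no
role in it.
\medskip

A {\em configuration} $\omega$ is a choice of one diagonal, black or white, in
each face. The chosen diagonals are called {\em open}. The components of the
graph which they form, including isolated vertices, are the black and white
{\em clusters}. We write $A\lra A'$ if a black cluster contains a vertex of $A$
and a vertex of $A'$. An event is increasing if it is preserved by opening black
diagonals. The closed disc of radius $n$ about $o$ is denoted by $B(o,n)$.

On a finite tiling $T$ the measure $\phi_T$ is proportional to
$q^{k(\omega)}\prod y$. Here $k(\omega)$ counts the black clusters, and the
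product of the weights (\ref{weights}) is taken over the open black diagonals. For
a bounded set $D$ the {\em free} measure $\phi^0_D$ is defined in the same way on
the black vertices of $\Gamma$ in $D$ and the diagonals between them. In the
{\em wired} measure $\phi^1_D$ all vertices with a neighbour outside $D$ are
identified. The following properties are standard \cite{G06}.

(i) These measures satisfy the FKG inequality and increase with the weights.

(ii) In any random-cluster measure on a larger graph, the conditional law in $D$
given the other diagonals lies between $\phi^0_D$ and $\phi^1_D$. In particular
$\phi^0_D$ increases with $D$, and the limits $\phi^0_\Gamma\le\phi^1_\Gamma$
exist. Given all the other diagonals, a black diagonal is closed with probability
between $1/(1+y)$ and $q/(q+y)$.

(iii) The white diagonals form a random-cluster configuration with the weights
$q/y$, free and wired conditions being exchanged. Since $x(\pi-\theta)=1/x(\theta)$,
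these are again the weights (\ref{weights}).

(iv) Let $\omega_D$ be the union of the black clusters contained in $D$. Let $\mu$
be a random-cluster measure on a tiling which agrees with $\Gamma$ in the
2-neighbourhood of $D$, or a limit of such measures. Then for increasing $E$
\begin{equation}\label{shield}
 \mu(\omega_D\in E)\le\phi^0_D(E).
\end{equation}
This holds because, given the clusters which leave $D$, the rest of the
configuration has the free law on a subgraph of $D$.
\medskip

The role of 3D consistency is played by the star--triangle transformation. Three
rhombi around an interior vertex of degree 3 form a hexagon, the projection of a
cube. A {\em flip} replaces them by the other three faces of the cube, so that the
central vertex is removed and a new one is created. The flip extends to a random
map of configurations which changes nothing outside the hexagon, preserves the
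connections inside the hexagon between its six boundary vertices, and carries
$\phi_T$ to the measure of the new tiling \cite[Section 2]{DLM}.

Explicitly, consider the three boundary vertices which have the colour of the new
centre. Let $y_1,y_2,y_3$ be the weights (\ref{weights}) of the diagonals joining
them to this centre. If some of the three vertices were connected inside the
hexagon, then exactly these are joined to the centre. Otherwise the centre is left
isolated, or is joined to the $j$-th vertex alone, with probabilities proportional
to $q,y_1,y_2,y_3$. Fresh randomness is used for every flip. The normalizing
factor is given by the star--triangle relation
\begin{equation}\label{star}
 q+y_1+y_2+y_3=y_1y_2y_3/q.
\end{equation}

Finally, we record two elementary estimates:
\begin{equation}\label{xest}
 (\log x)'\ge\tfrac12\ \text{ on }(0,\pi),\qquad
 x(\theta)\le\min\{1,\tfrac23\theta\}\ \text{ for }\theta\le\tfrac\pi2.
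\end{equation}
For the first, $t\cot t\ge\frac35$ on $(0,\frac\pi3]$ gives
$(\log x)'\ge\frac35(\frac1\theta+\frac1{\pi-\theta})$. The second follows from
$x(\frac\pi2)=1$ and $\sin\eta(\pi-\theta)\ge\sin\frac{\pi\eta}2\ge\frac32\eta$.
Both pass to the limit $\eta=0$.

\section{Crossing problems}\label{s:cross}

\begin{definition}\label{def:bxp}
A quad-graph $\Gamma$ has the {\em box-crossing property} if there are $n_0$ and
positive numbers $c(\rho)$, $\rho\ge1$, such that the following holds for both
colourings. If $n\ge n_0$, $|a-b|\le\rho n$ and $D$ is the $n$-neighbourhood of
the segment $[a,b]$, then
\begin{equation}\label{bxp}
 \phi^0_D\bigl(B(a,n)\lra B(b,n)\bigr)\ge c(\rho).
\end{equation}
\end{definition}

By (ii) and (iii) this is the usual strong Russo--Seymour--Welsh property. A large
rectangle of a given shape, in any position, is crossed with probability bounded
away from 0 and 1, whatever the boundary conditions at a proportional distance.
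Intersecting finitely many crossings and using (i)--(iii), one obtains the
following familiar consequences. Their constants depend only on those in the
definition.

(C1) For large $n$, whatever the configuration outside the annulus
$B(o,2n)\setminus B(o,n)$, this annulus contains an open circuit of a prescribed
colour around $o$ with probability at least $c$.

(C2) For $1\le s\le R$ and any boundary conditions outside $B(o,R)$, the
probability that a cluster of either colour meets $B(o,s)$ and leaves $B(o,R)$ is
at most $C(s/R)^c$.

(C3) If two paths $A,A'$ of diameter at least $\delta n$ meet the same disc of
radius $n\ge n(\delta)$, then $\phi^0_\Gamma(A\lra A')\ge c(\delta)>0$. For this
one takes black circuits in two small annuli traversed by $A$ and $A'$ and joins
them by a crossing. A black circuit can meet a path only at black vertices.

\paragraph{Example 1.} The tiling by unit squares will be denoted by $\square$. It
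carries the critical model on the square lattice and has the box-crossing property
by \cite{DST}. This is the only crossing estimate which we take from the
literature.

\paragraph{Example 2.} A quad-graph is {\em layered} if, after a rotation, it is
divided by horizontal lines $\ell_j$, $j\in\Integer$, into rows, the $j$-th row
consisting of rhombi with the sides $1$ and $e^{i\alpha_j}$, $0<\alpha_j<\pi$.
The heights $\sin\alpha_j$ of the rows may be arbitrarily small. Then neither the
weights nor the number of vertices in a unit disc are bounded.

\paragraph{Example 3.} Let $\gamma$ be a path which is monotone in the direction
$\nu$. Continue it to infinity at both ends by edges equal to $\nu$, and translate
the resulting broken line by all integer multiples of the perpendicular vector
$i\nu$. This defines a layered quad-graph $L(\gamma)$ containing $\gamma$, with
rows parallel to $i\nu$. We colour it so that $\gamma$ keeps its colours. If
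$\gamma$ is straight we take $\nu$ along it, and then $L(\gamma)$ is a copy of
$\square$. The same is true if $\gamma$ is a single vertex.

\section{Inserting and erasing of strips}\label{s:BT}

Let $T$ be a polygon and $e$ a unit vector not parallel to any of its edges. We
picture $e$ as pointing upwards. A {\em cut} is a path from the leftmost vertex of
$T$ to the rightmost one, all of whose edges go to the right. By convexity, every
path going to the right extends to a cut. To {\em insert a strip} along a cut
$\sigma$, translate the faces above $\sigma$ by $e$, reverse their colours, and
fill the gap between $\sigma$ and $\sigma+e$ by rhombi. We obtain a polygon
$T^\sigma$ which covers the set $T+[0,e]$, whichever cut was chosen. We write
$\bar v=v+e$ for the translated copy of a vertex $v$.

Denote the vertices of a face $F$ by $v,v_1,v_2,v_{12}$, where the {\em bottom}
$v$ is the vertex from which $e$ points into $F$, and the {\em top} $v_{12}$ is
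opposite to it. A vertex is the bottom of at most one face.

If $\sigma$ is not the upper boundary of $T$, then some face above it has both
edges $vv_1$, $vv_2$ on $\sigma$. Indeed, take a piece of $\sigma$ which meets the
upper boundary only at its two ends. Each of its $k$ edges contains the bottom of
the face above that edge. These bottoms are among the $k-1$ inner vertices of the
piece, so two of them coincide.

For such a face the vertex $\bar v$ has degree 3 in $T^\sigma$. The flip at
$\bar v$ creates the vertex $v_{12}$ and gives $T^{\sigma'}$, where the cut
$\sigma'$ passes above $F$. Repeating this in a deterministic order, we bring the
strip to the upper boundary and recover $T$, with the strip attached outside. We
call this {\em erasing} the strip. It is the B\"acklund transformation of
\cite{AV}, with the random flip in place of the equations on a cube.

Now let $T_0,T_1,\dots,T_m$ be polygons, each obtained from the previous one by
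inserting a strip, with arbitrary directions and cuts. Erase the strips in the
reverse order, leaving those already erased where they are. This turns $T_m$ into
a polygon $\widehat T_0\supset T_0$ and carries $\phi_{T_m}$ to
$\phi_{\widehat T_0}$. A vertex of $T_0$ which lies on or below each of the cuts
is called {\em fixed}. No flip removes it, so the connections between fixed
vertices are preserved.

The {\em image} of a cluster under a flip is the cluster which contains its
surviving vertices; it is empty if there are none. Iterating, we define the image
of any union of clusters under the erasing.

\begin{theorem}\label{th:speed}
There is an absolute constant $\lambda\ge1$ with the following property. Let
$m\le n$, let a configuration on $T_m$ be given, and let $K$ be a union of its
clusters contained in a disc of radius $n^2$. Then, with probability at least
$1-\exp(-n)$, every vertex of the image of $K$ in $\widehat T_0$ lies within
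distance $\lambda n$ of $K$.
\end{theorem}
\begin{proof}
Consider first the erasing of one strip. For a face $F$ above the cut let
$\theta_1,\theta_2$ be the angles between $e$ and the edges $vv_1$, $vv_2$. Put
$\theta=\theta_1+\theta_2$ and $d_F=|v_{12}-v|=2\cos\frac\theta2$. The new vertex
$v_{12}$ can be joined to $v$, $\bar v_1$ and $\bar v_2$, by diagonals which
bisect the angles $\theta$, $\pi-\theta_2$ and $\pi-\theta_1$. It is joined to
$v$ alone only when the flip is random, and by (\ref{star}) this outcome then has
probability
\[
 p_F=x(\theta_1)x(\theta_2).
\]
We may therefore {\em mark} the faces in advance, independently and with
probabilities $p_F$, in such a way that this outcome occurs only at marked faces.
We claim that
\begin{equation}\label{pF}
 p_F\le\exp(-d_F/2),\qquad p_Fd_F\le3\,{\rm area}(F).
\end{equation}
The first bound follows from (\ref{xest}), since
$p_F=x(\theta_1)/x(\pi-\theta_2)$ and $d_F\le\pi-\theta$. As the area equals
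$d_F\sin\frac\theta2$, the second bound says that $p_F\le3\sin\frac\theta2$. This
is trivial for $\theta\ge\frac\pi2$, and otherwise it follows from
$p_F\le\frac23\theta$.

A {\em chain} is a sequence of faces in which the top of each face is the bottom
of the next. Its length is the sum of the numbers $d_F$. A chain has at most one
continuation at each step. For $z\in\Integer^2$ let $\xi(z)$ be the greatest
length of a chain of marked faces starting at a vertex in $B(z,3)$, or 0 if there
is none.

Suppose that $\xi(z)\ge t\ge3$, and take the shortest initial part of such a chain
which has length at least 1. Its length is less than 3, and its faces lie in
$B(z,6)$. Each of them is marked and is followed by a marked chain of length at
least $t-3$. For a given face $F$ this has probability at most
$p_F\exp(-(t-3)/2)$, by the first bound in (\ref{pF}). The sum of $d_F$ over the
faces in $B(z,6)$ with this property is at least 1. Hence Markov's inequality and
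the second bound give
\begin{equation}\label{xi}
 {\mathbb P}(\xi(z)\ge t)\le\exp(-(t-3)/2)\sum_{F\subset B(z,6)}p_Fd_F
 \le C_1\exp(-t/2).
\end{equation}
The constant $C_1$ is absolute, and we take it so large that the final bound holds
for all real $t$.

Note that, as long as a vertex exists, it either always or never belongs to the
current image of $K$. Let a newly created vertex $v_{12}$ belong to this image. If
it is joined to $\bar v_1$ or $\bar v_2$, then it lies within distance 2 of a
vertex of $K$, because $\bar v_1$ and $\bar v_2$ were present before the erasing.
Otherwise its face is marked and $v$ belongs to the image. In this case either $v$
lies on the initial cut, and so belongs to $K$, or it was created earlier and we
repeat the argument for it. Thus every vertex of the image is the end of a marked
chain, possibly empty, which starts within distance 2 of a vertex of $K$. For the
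points $z'$ and $z$ of $\Integer^2$ nearest to these two vertices we obtain
$|z'-z|\le4+\xi(z)$.

For $m$ strips we have independent random fields $\xi_1,\dots,\xi_m$. A vertex of
the final image at distance more than $\lambda n$ from $K$ produces points
$z_0,\dots,z_m\in\Integer^2$, with $z_0$ within distance 1 of $K$, such that
\[
 \xi_k(z_{k-1})\ge|z_k-z_{k-1}|-4\ \text{ for all }k,\qquad
 \sum_k|z_k-z_{k-1}|\ge\lambda n-2.
\]
By (\ref{xi}) and independence, the probability that such points exist is at most
\[
 C_2n^4\exp\Bigl(-\frac{\lambda n-2}4\Bigr)
 \Bigl(C_1\sum_{z\in\Integer^2}\exp(2-|z|/4)\Bigr)^n
\]
with an absolute constant $C_2$. This is less than $\exp(-n)$ if $\lambda$ is
large enough.
\end{proof}

\paragraph{Remark.} Grimmett and Manolescu \cite{GM} controlled the drift of an
open path on a square lattice by a growth process driven by the random outcomes of
the flips, and the argument above is of the same kind. The bounds (\ref{pF}) are
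what make it independent of the tiling: they replace the number of faces by length
and area.
\medskip

Next we use the strips to build a piece of $L(\gamma)$ around a monotone path
$\gamma$. Let $L_n(\gamma)$ be the finite part of $L(\gamma)$ obtained by adding
$2n$ edges at each end of $\gamma$ and making $2n$ translations to each side. If
$o\in\gamma\subset B(o,n)$, then $L_n(\gamma)$ covers $B(o,n)$.

\begin{theorem}\label{th:block}
Let $\gamma$ be a monotone path in a polygon $T_0$. One can insert $8n$ strips so
that the vertices of $\gamma$ are fixed and $T_{8n}$ contains, around $\gamma$, a
combinatorial copy of $L_n(\gamma)$ whose vertices are as close as we wish to those
of $L_n(\gamma)$.
\end{theorem}
\begin{proof}
Take a generic unit vector $e$ so close to $\nu$ that all edges of $\gamma$ have
positive scalar product with $e$, that is, point upwards. Let $w$ be the final
vertex of $\gamma$. Form a cut $\sigma$ by going from $w$ to the right and to the
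left, always along the highest available edge. We claim that $\gamma$ lies on or
below $\sigma$.

Suppose not. Follow $\gamma$ backwards from $w$, so that all its edges point
downwards, and let it first pass above $\sigma$ at a vertex $u$, along an edge
$a$. By the choice of $\sigma$ we have $u\ne w$. By symmetry assume that $u$ is to
the right of $w$. Then $a$ cannot go to the right, so it goes to the left and lies
above the edge $a'$ by which $\sigma$ arrives at $u$. Fact (a), applied to our two
paths from $w$ to $u$, shows that $a'$ points downwards. Hence $-a'$ points
upwards and to the left. So does $a$, which lies above it, and this is a
contradiction.

The insertion along $\sigma$ therefore leaves $\gamma$ in place and creates the
edge $e$ at $w$. The extended path is still monotone in the direction $\nu$. We do
this $2n$ times, and then $2n$ times at the other end, reversing the path and
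$\nu$.

The extended path is a part of a cut for every generic direction close to
$\pm i\nu$. Insert $2n$ strips along it with directions close to $i\nu$. Each one
pushes the previous ones away from the path as a whole, since their faces built on
the path lie above the cut. Then insert $2n$ strips with directions close to
$-i\nu$.
\end{proof}

\section{Uniqueness of the measure and transplantation of paths}\label{s:uniq}

\begin{theorem}\label{th:uniq}
For every rhombic quad-graph $\phi^0_\Gamma=\phi^1_\Gamma$, and under this measure
all black and white clusters are almost surely finite.
\end{theorem}
\begin{proof}
Let $o$ be a white vertex and $D=B(o,10\lambda n)$. By (c) there is a polygon
$T_0$ which agrees with $\Gamma$ in the 2-neighbourhood of $D$. Apply Theorem
\ref{th:block} to $\gamma=\{o\}$, so that $L(\gamma)=\square$.

Use (C1) in dyadic annuli to find a black circuit inside a white one. This shows
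that, for any boundary conditions on $L_n(\gamma)$, there is with probability
$1-o(1)$ an open black circuit around $o$ whose cluster lies in $B(o,n)$.
Probabilities on a finite graph are continuous in the angles. So the same holds in
$T_{8n}$, with $B(o,n+1)$, if the copy is close enough.

Now erase the strips. A flip replaces the passages of a closed open walk through a
hexagon by passages with the same ends. The fixed vertex $o$ is never inside the
hexagon, so the winding number about $o$ is preserved. By Theorem \ref{th:speed},
with probability $1-o(1)$ the configuration on $\widehat T_0$ has an open black
circuit around $o$ whose cluster lies in $D$. By (\ref{shield}), the
$\phi^0_D$-probability of a black circuit around $o$ tends to 1 as $n\to\infty$.

Thus all white clusters are finite under $\phi^0_\Gamma$. Exchanging the colours,
we see that all black clusters are finite under $\phi^1_\Gamma$. Now apply
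(\ref{shield}) to $\mu=\phi^1_\Gamma$ and an increasing local event, and let $D$
grow. This gives $\phi^1_\Gamma\le\phi^0_\Gamma$.
\end{proof}

We denote this measure by $\phi_\Gamma$. Say that finite or infinite tilings
$T^{(j)}$ {\em approximate} $\Gamma$ if each finite part of $\Gamma$ has, for
large $j$, a combinatorial copy in $T^{(j)}$ whose vertices converge to the
original ones. In this case (ii) and Theorem \ref{th:uniq} show that the
probabilities of local events converge. Since the clusters of $\phi_\Gamma$ are
finite, the joint law of the clusters of finitely many given vertices converges as
well. We refer to this as {\em locality}.

\begin{theorem}\label{th:trans}
Let $\gamma$ be a monotone path in a rhombic quad-graph $\Gamma$.

1) The partition of the vertices of $\gamma$ into clusters has the same law under
$\phi_\Gamma$ and $\phi_{L(\gamma)}$.

2) Suppose that $L(\gamma)$ has the box-crossing property. If
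$o\in\gamma\subset B(o,s)$ and $1\le s\le R$, then
\begin{equation}\label{U}
 \phi_\Gamma\bigl(\text{a black or white cluster meets $\gamma$ and leaves }
 B(o,R)\bigr)\le C(s/R)^c,
\end{equation}
where $C,c>0$ depend only on the constants of that property.
\end{theorem}
\begin{proof}
1) Apply Theorem \ref{th:block} with $n\to\infty$, with ever closer copies, and
with polygons $T_0$ containing ever larger parts of $\Gamma$. Then $T_{8n}$
approximates $L(\gamma)$ and $\widehat T_0$ approximates $\Gamma$. The erasing
preserves the partition, so the claim follows by locality.

2) Put $n=\lfloor R/(10\lambda)\rfloor$. We may assume $n\ge s$, since otherwise
the bound is trivial for large $C$. By (C2) for $L(\gamma)$, and for a close
enough copy, the clusters of $T_{8n}$ which meet $\gamma$ lie in $B(o,n+1)$ except
with probability $2C(s/n)^c$. Their images are the clusters of $\widehat T_0$
which meet $\gamma$. By Theorem \ref{th:speed} they lie in $B(o,10\lambda n)$,
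except with an additional probability $\exp(-8n)$. It remains to let $T_0$ grow.
\end{proof}

\paragraph{Remark.} Part 1) is a form of Baxter's $Z$-invariance \cite{Bax}, and
it corresponds to the transparency of defects in \cite{AV}. A related statement
for graphs whose measure is assumed to be unique appears in \cite{HM}. Note that
the bound (\ref{U}) does not involve the number of edges of $\gamma$.

\section{Box-crossing theorem}\label{s:main}

\begin{theorem}\label{th:main}
Let $1\le q\le4$. Every rhombic quad-graph has the box-crossing property, and the
constants $n_0$ and $c(\rho)$ can be chosen the same for all quad-graphs.
\end{theorem}

We first show how to glue connections between short paths into long crossings.
This is then applied twice: to horizontal paths in a layered quad-graph, and to
monotone paths in an arbitrary one.

\begin{proof}[Proof (gluing)]
Let $\cal A$ be a family of paths in $\Gamma$ which is closed under taking
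subpaths and contains, for each vertex, paths going from it arbitrarily far.
Suppose that all of them satisfy (\ref{U}) with the same $C,c$. Fix
$\delta\in(0,\frac1{20}]$ with $C(10\delta)^c\le\frac18$, and let $r\ge1/\delta$.
We say that a vertex $v$ is {\em $\kappa$-linked} to a vertex $v'$ if
$|v-v'|\ge r/2$ and there are paths $A,A'\in\cal A$, each with at least one edge,
such that
\[
 v\in A\subset B(v,\delta r),\qquad v'\in A'\subset B(v',\delta r),\qquad
 \phi_\Gamma(A\lra A')\ge\kappa.
\]
Choose $M\ge1$ with $CM^{-c}\le\kappa/4$. We claim that if $v_{j-1}$ is
$\kappa$-linked to $v_j$ for $j=1,\dots,k$, and a bounded set $D$ contains all the
discs $B(v_j,Mr)$, then
\begin{equation}\label{glue}
 \phi^0_D\bigl(B(v_0,r)\lra B(v_k,r)\bigr)\ge(\kappa/4)^k.
\end{equation}

Let $A_j,A'_j$ be the paths of the $j$-th link. By (\ref{U}), with
$\phi_\Gamma$-probability at least $\kappa/2$ they are joined by a cluster
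contained in $D$. Hence $\phi^0_D(A_j\lra A'_j)\ge\kappa/2$ by (\ref{shield}).

For $0<j<k$ put $W=A'_j\cup A_{j+1}$; this is a connected set containing $v_j$.
Let $E_j$ be the increasing event that some connected union $X$ of open black
diagonals in $B(v_j,r/5)$ meets every curve going from $W$ to the outside of this
disc.

With probability at least $\frac34$, all white clusters meeting $W$ lie in
$B(v_j,r/10)$. In that case let $Y$ be the union of the closed faces of the black
graph which are centred at the vertices of these clusters. It is a connected
compact subset of $B(v_j,r/5)$ which contains $W$, and its boundary consists of
open black diagonals. The boundary of the unbounded component of the complement of
$Y$ is connected, and it can be taken for $X$.

Moreover, fix in advance a path of $\cal A$ which starts at $v_j$ and stops on
leaving $B(v_j,r/5)$. It meets $X$ at a black vertex. By (\ref{U}), the clusters
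meeting this path lie in $D$ with probability at least $\frac34$. Therefore
$\phi_\Gamma(\omega_D\in E_j)\ge\frac12$, and so $\phi^0_D(E_j)\ge\frac12$.

An open black path from $A_j$ to $A'_j$ is contained neither in $B(v_{j-1},r/5)$
nor in $B(v_j,r/5)$. So on the events $E_j$ all these paths are connected to each
other, and (\ref{glue}) follows from the FKG inequality.
\end{proof}

\begin{proof}[Proof (crossing of the rows)]
Let $\Gamma$ be layered. By Examples 1 and 3 and Theorem \ref{th:trans}, its
horizontal paths satisfy (\ref{U}) with constants depending only on $q$. Take them
as $\cal A$, and let $\delta$ be as above. Let $A\subset\ell_0$ be a path with
$\lfloor\delta r\rfloor$ edges, and let $\ell_k$ be at distance at most $2r$ from
$\ell_0$. We prove that
\begin{equation}\label{rows}
 \phi_\Gamma(A\lra\ell_k)\ge\kappa_0\qquad\text{for }r\ge r_0,
\end{equation}
where $\kappa_0>0$ and $r_0$ depend only on $q$. By symmetry let $k>0$. The
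difficulty is that $k$ is not bounded in terms of $r$.

1) We use the exchange of adjacent rows \cite{GM,DLM}. Suppose that two adjacent
rows have different angles, and take a large block of rows and columns. On one
side of the block the two rows form a concave corner. Fill it with a rhombus and
move this rhombus by flips to the other side. This exchanges the rows. It changes
no diagonal outside them and preserves the connections between the vertices off
their common line. By locality, the exchange in $\Gamma$ preserves the law of the
configuration below the two rows. It also preserves the probability of
$A\lra\ell_j$, provided that the common line is neither $\ell_0$ nor $\ell_j$.

It follows that $\phi_\Gamma(A\lra\ell_j)$ is a function $f(S)$ of the unordered
collection $S$ of the angles of the rows between $\ell_0$ and $\ell_j$. To see
that the other rows do not matter, replace all sufficiently remote rows by rows of
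squares; by locality this costs arbitrarily little. Then bring any number of these
rows just below $\ell_0$ and just above $\ell_j$ by exchanges, and use locality
again. We have $f(\emptyset)=1$.

2) Let $t=27\sin\alpha\le1$. We claim that
\begin{equation}\label{thin}
 f(S\cup\{\alpha\})\ge(1-t)f(S)+t\,f(S\cup\{\tfrac\pi2\}).
\end{equation}
Compare the quad-graphs in which the rows above $\ell_0$ are
$S,\alpha,\frac\pi2$ and $S,\frac\pi2,\alpha$, the other rows being the same. Let
$\ell_j$ be the upper line of $S$. Let $N$ be the number of black vertices of
$\ell_j$ connected to $A$ by open black paths which do not go above $\ell_j$. By
1), $N$ has the same law in both graphs. The set $A$ is connected to $\ell_j$ but
not to $\ell_{j+1}$ exactly when $N\ge1$ and the $2N$ black diagonals going up
from these vertices are closed.

In a row of squares each of these diagonals is closed with conditional probability
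at least $\frac13$, by (ii). In the row $\alpha$, one of the two diagonals at each
vertex has the weight $\sqrt q/x(\alpha')$, where
$\alpha'=\min\{\alpha,\pi-\alpha\}$. By (ii) and (\ref{xest}) it is closed with
conditional probability at most $\sqrt q\,x(\alpha')\le3\sin\alpha=t/9$. Hence
\[
 f(S)-f(S\cup\{\alpha\})\le{\mathbb E}[(t/9)^N;N\ge1]
 \le t\,{\mathbb E}[9^{-N};N\ge1]
 \le t\bigl(f(S)-f(S\cup\{\tfrac\pi2\})\bigr),
\]
which is (\ref{thin}).

Apply (\ref{thin}) in turn to all the rows between $\ell_0$ and $\ell_k$ which
have $27\sin\alpha\le1$. Each of them is replaced by a row of squares with
probability $27\sin\alpha$ and is deleted otherwise. We get
$\phi_\Gamma(A\lra\ell_k)\ge{\mathbb E}f(S')$ for a random collection $S'$ with
${\mathbb E}|S'|\le27\sum\sin\alpha_j\le54r$. With probability at least $\frac12$
it has at most $n=\lceil108r\rceil$ elements.

3) It remains to bound $f(S)$ from below when $1\le|S|\le n$. Let $T_0$ be a large
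square of the tiling $\square$, with $A$ in the middle of its horizontal midline.
Along cuts containing this midline insert strips with generic directions close to
$e^{i\alpha}$, $\alpha\in S$. The vertices of $A$ are fixed. As the square grows
and the directions converge, the resulting polygons approximate the layered graph
which has the rows $S$ above $\ell_0$ and squares elsewhere. The polygons
$\widehat T_0$ approximate $\square$.

Suppose that before the erasing the black clusters meeting $A$ do not reach the
upper line of $S$ and stay within distance $n^2/2$ of an end of $A$. By Theorem
\ref{th:speed}, except with probability $\exp(-n)$, their images do not reach the
height $h=\lceil(\lambda+2)n\rceil$. Passing to the limit and using (\ref{U}) for
$A$, we obtain
\[
 \phi_\square(A\lra\ell_h)\le f(S)+C(2r/n^2)^c+\exp(-n).
\]
For large $r$ the left hand side is bounded below by a positive constant, by (C3)
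for $\square$. The last two terms tend to zero. This proves (\ref{rows}).
\end{proof}

\begin{proof}[Proof (layered quad-graphs)]
We keep the same $\cal A$ and $\delta$, and take $r$ to be a large integer. All
constants below depend only on $q$. Let $v$ be a vertex, and let $A$ be a
horizontal path with $\lfloor\delta r\rfloor$ edges starting at $v$.

Apply Theorem \ref{th:trans}, part 1), to a horizontal path containing $A$ and
$A\pm r$, and then use (C3) for $\square$. This shows that $v$ is $\kappa$-linked
to $v\pm r$ for some constant $\kappa>0$.

Next let $\ell$ be the first of the lines $\ell_j$ which lies at least $r$ above
$v$; its distance from $v$ is at most $r+1$. By (\ref{rows}) and (\ref{U}) there
is $M_1$ such that $A\lra\ell\cap B(v,M_1r)$ with probability at least
$\kappa_0/2$. The vertices of this part of $\ell$ are covered by a bounded number
of horizontal paths with $\lfloor\delta r\rfloor$ edges starting in it. So, after
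decreasing $\kappa$, the vertex $v$ is $\kappa$-linked to some vertex of
$\ell\cap B(v,M_1r)$. The same is true downwards.

Now follow a segment $[a,b]$ by such links, starting at a vertex within distance 2
of $a$. Make one vertical step towards the height of $b$, return to the segment by
horizontal steps, and repeat. When the height of $b$ is reached or passed, move
horizontally towards $b$. This takes $O(1+|a-b|/r)$ steps, stays within distance
$(M_1+3)r$ of the segment, and ends within distance $3r$ of $b$. Given the scale
$n$ of Definition \ref{def:bxp}, take $r=\lfloor n/(M+M_1+4)\rfloor$. Then
(\ref{glue}) gives (\ref{bxp}). The colouring was arbitrary, so all layered
quad-graphs have the box-crossing property with the same constants.
\end{proof}

\begin{proof}[Proof (general case)]
Let $\Gamma$ be arbitrary and let $\cal A$ consist of all its monotone paths. By
(b) they go arbitrarily far from each vertex. All the graphs $L(\gamma)$ are
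layered, so by the previous step and Theorem \ref{th:trans} the bound (\ref{U})
holds with constants depending only on $q$. Let $\delta$ correspond to these
constants, and let $r$ be large.

Take vertices $v,v'$ with $r/2\le|v-v'|\le2r$ and join them by a monotone path
$\gamma$. We need no bound on its length or diameter. Let $A$ be its initial part,
up to the first exit from $B(v,\delta r/2)$, and let $A'$ be the similar part at
$v'$. By Theorem \ref{th:trans}, part 1), and (C3) for $L(\gamma)$,
\[
 \phi_\Gamma(A\lra A')=\phi_{L(\gamma)}(A\lra A')\ge\kappa,
\]
where $\kappa>0$ depends only on $q$. Thus $v$ is $\kappa$-linked to $v'$.

Finally, put $r=n/(M+3)$, mark points on $[a,b]$ with spacing $r$ starting from
$a$, and choose a vertex within distance 2 of each of them. Then (\ref{glue})
gives (\ref{bxp}).
\end{proof}

\section{One-arm probability and the phase transition}\label{s:phase}

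For a black vertex $v$ let $\pi_\Gamma(v,n)$ be the $\phi_\Gamma$-probability that
its cluster leaves $B(v,n)$. On the square tiling we write $\pi_\square(n)$.

\begin{theorem}\label{th:arm}
There is $C$, depending only on $q$, such that for all $\Gamma$, $v$ and $n\ge1$
\[
 C^{-1}\pi_\square(n)\le\pi_\Gamma(v,n)\le C\pi_\square(n).
\]
\end{theorem}

In particular, if the one-arm exponent exists on one isoradial graph, then it
exists and has the same value on all of them.

\begin{proof}
By monotonicity in $n$ it is enough to consider large $n$. Let $\gamma$ be a
monotone path from $v$ to a vertex outside $B(v,2n)$. Let $E$ be the event that
$v$ is connected to a vertex of $\gamma$ outside $B(v,n)$. In any quad-graph
$\Gamma'$ containing $\gamma$ we have
\[
 c\,\pi_{\Gamma'}(v,n)\le\phi_{\Gamma'}(E)\le\pi_{\Gamma'}(v,n).
\]
For the lower bound, add to the arm black circuits in the annuli with radii
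$n/2,n$ and $n,2n$, together with a black crossing of both annuli. The outer
circuit meets $\gamma$, so $E$ occurs, and Theorem \ref{th:main} and the FKG
inequality give the estimate.

By Theorem \ref{th:trans}, $E$ has the same probability in $\Gamma$ and in
$L(\gamma)$. So the one-arm probabilities of these graphs are comparable. Repeat
the argument in $L(\gamma)$, with a straight path from $v$ parallel to the rows.
This compares $L(\gamma)$ with $\square$.
\end{proof}

Now multiply all the weights (\ref{weights}) of the black diagonals by $\beta>0$,
and denote the free and wired limits by $\phi^0_{\Gamma,\beta}$ and
$\phi^1_{\Gamma,\beta}$. The value $\beta=1$ is described by Theorems
\ref{th:uniq} and \ref{th:main}.

\begin{theorem}\label{th:phase}
On every rhombic quad-graph the critical value of $\beta$ equals 1. More
precisely:

1) if $\beta<1$, then for every point $o$ the $\phi^1_{\Gamma,\beta}$-probability
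that a black cluster meets $B(o,1)$ and leaves $B(o,R)$ is at most $C\exp(-cR)$,
where $C,c>0$ depend only on $q$ and $\beta$;

2) if $\beta>1$, then $\phi^0_{\Gamma,\beta}$-almost surely there is an infinite
black cluster.
\end{theorem}
\begin{proof}
1) We follow the method of Duminil-Copin, Raoufi and Tassion. Their inequality
\cite[Theorem 1.1]{DRT} applies to a random-cluster measure $\mu$ with $q\ge1$ on
a finite graph, an increasing event $E$, and an algorithm which determines $E$ by
examining the edges one by one. If it examines the edge $g$ with probability
$\delta_g$, then
\[
 \mu(E)(1-\mu(E))\le\sum_g\delta_g\,{\rm Cov}_\mu(1_E,\omega_g).
\]

Let $\mu_\beta$ be the wired measure in $B(o,5n)$ with $\beta\le1$ and $n$ large.
Let $E$ be the event that an open black path goes from $B(o,n)$ to the outside of
$B(o,2n)$. For an integer $k\in(n,2n)$, examine the black diagonals which meet the
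circle of radius $k$ about $o$, and then explore the clusters of their ends inside
$B(o,2n+2)$. This determines $E$. By (i) and (C2), a diagonal at distance $d$ from
the circle is examined with probability at most $C(1+d)^{-c}$, where we may take
$c<1$. The average of this bound over $k$ is $O(n^{-c})$. Hence
\[
 \beta\frac{d}{d\beta}\mu_\beta(E)=\sum_g{\rm Cov}_{\mu_\beta}(1_E,\omega_g)
 \ge c'n^c\mu_\beta(E)(1-\mu_\beta(E)).
\]
By (C1) for white circuits, $\mu_1(E)$ is bounded away from 1. Integration gives
$\mu_\beta(E)\le\varepsilon_n=C\beta^{c'n^c}$, uniformly in $\Gamma$ and $o$.

Fix $\beta<1$ and call a point $o\in n\Integer^2$ bad if its event $E$ occurs. By
(ii), any $j$ points at mutual distances greater than $11n$ are all bad with
$\phi^1_{\Gamma,\beta}$-probability at most $\varepsilon_n^j$. An open black path
of diameter $R\ge10n$ produces a self-avoiding sequence of at least $cR/n$ bad
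points, with steps to one of the eight nearest points of $n\Integer^2$. A fixed
fraction of them are at mutual distances greater than $11n$. Choosing $n$ so that
$\varepsilon_n$ is small and summing over the sequences, we obtain 1).

2) By (iii), the white clusters under $\phi^0_{\Gamma,\beta}$ satisfy the bound of
part 1). If all black clusters are finite, then every disc $B(0,R)$ is surrounded
by an open white circuit. Such a circuit meets the positive real axis at a point
$t\ge R$ and has diameter at least $t$. The probability of this is at most
$C\sum_{j\ge R-1}\exp(-cj)$, which tends to zero as $R\to\infty$.
\end{proof}

\section{Concluding remarks}\label{s:conc}

For $1\le q\le4$ the criticality of the canonical weights and the crossing
estimates need no assumption on the isoradial graph. The shapes of the rhombi
entered the estimates only through (\ref{pF}) and (\ref{thin}). Both say that the
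influence of a flat rhombus is bounded in proportion to its area.

We have not proved that the scaling limit is the same on all isoradial graphs, as
conjectured in \cite{HM}. Theorem \ref{th:speed} bounds the displacement of the
clusters by $\lambda n$. To carry a scaling limit from the inserted square block to
$\Gamma$ in the same way, one would need the displacement of the large clusters to
be $o(n)$.

Events with several arms have not been considered here, and neither has the case
$q>4$. For $q>4$ the strips can still be inserted and erased. However, the
inserted block then remains sensitive to its boundary conditions, so the argument
of Section \ref{s:uniq} does not apply.

\end{document}
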